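\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\calL}{\mathcal L}
\newcommand{\calE}{\mathcal E}
\newcommand{\calS}{\mathcal S}
\newcommand{\calT}{\mathcal T}
\newcommand{\bH}{\mathbf H}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\osc}{osc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Optimal interior regularity]{Optimal interior regularity for the linearized Monge--Amp\`ere equation with bounded density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be a convex function with $\lambda\le\det D^2\phi\le\Lambda$, and let $\Phi$ be the matrix of cofactors of $D^2\phi$. Solutions of $\trace(\Phi D^2u)=0$ are H\"older continuous by a theorem of Caffarelli and Guti\'errez. In the plane they are $C^{1,\alpha}$, and entire Lipschitz solutions are affine. We show that both planar statements are false in every dimension $n\ge3$, even when $D^2\phi$ is bounded between positive multiples of the identity. We also determine the regularity that holds for all $\lambda$ and $\Lambda$. The optimal H\"older exponent is $1/4$ for $n=3$, there is no positive one for $n\ge4$, and the optimal integrability exponent of the gradient is $2$ for all $n\ge3$.
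\end{abstract}

\maketitle

\section{Introduction}

Solutions of uniformly elliptic equations with measurable coefficients are H\"older continuous, by the theorems of De Giorgi--Nash and Krylov--Safonov, see \cite[Chapters 8 and 9]{GiT}. The limits of these theorems are well understood. The exponent can be arbitrarily small for equations in divergence form when $n\ge2$ (Meyers \cite{M}), and for equations in non divergence form when $n\geq 3$ (Safonov \cite{Sa}). In the plane, solutions of equations in non divergence form are $C^{1,\alpha}$, see \cite[Chapter 12]{GiT}.

This paper deals with the same questions for the linearized Monge--Amp\`ere equation
\begin{equation}\label{linear}
\calL_\phi u:=\trace(\Phi D^2u)=f,\qquad \Phi:=(\det D^2\phi)(D^2\phi)^{-1},
\end{equation}
where the potential $\phi$ is convex and
\begin{equation}\label{det}
0<\lambda\le\det D^2\phi\le\Lambda .
\end{equation}
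The matrix $\Phi$ is divergence free, so $\calL_\phi$ is in both forms at once, but it need not be uniformly elliptic. Caffarelli and Guti\'errez \cite{CG} proved a Harnack inequality under \eqref{det}, and with it an interior H\"older estimate whose exponent depends on $n$, $\lambda$ and $\Lambda$. This estimate is a basic tool for affine maximal hypersurfaces, Abreu's equation and the semigeostrophic system, where \eqref{det} is typically all that is known about the density; see \cite{TW,D,L}.

Much more is true if $\det D^2\phi$ is continuous or close to a constant. In that case Guti\'errez and Nguyen obtained interior $C^{1,\alpha}$ and $W^{2,p}$ estimates \cite{GN1,GN2}; see \cite{LN1,LN2} for global estimates and \cite{TZ} for densities of VMO type. In two dimensions the gradient can be controlled without such an assumption. Savin \cite{S} proved that under \eqref{det} every globally Lipschitz solution of $\calL_\phi u=0$ in $\R^2$ is affine, and Wang and Zhou \cite{WZ} recently established the interior $C^{1,\alpha}$ estimate. To our knowledge it has remained open whether these two theorems hold for $n\ge3$, and more generally whether the estimate of \cite{CG} can be improved. The examples of Meyers and Safonov do not decide this, since they are not built from cofactor matrices of Hessians.

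Our main result gives a negative answer in every dimension $n\geq 3$ to the first question. It does so even under the stronger assumption
\begin{equation}\label{hess}
\Lambda^{-1}I\le D^2\phi\le\Lambda I .
\end{equation}

\begin{theorem}\label{main}
Let $n\ge3$. Let $\frac12<\alpha<1$ if $n=3$, and $0<\alpha<1$ if $n\ge4$. There exists $\Lambda>1$ for which the following hold.
\begin{enumerate}
\item[(a)] There are $\phi\in C^\infty(\R^n)$ satisfying \eqref{hess} and a nonconstant solution $u\in C^\infty(\R^n)$ of $\calL_\phi u=0$ such that $Du$ is bounded and $|u(x)|\le C(1+|x|)^\alpha$.
\item[(b)] There are $\phi_k,u_k\in C^\infty(B_1)$ such that $\phi_k$ satisfies \eqref{hess}, $\calL_{\phi_k}u_k=0$, both sequences converge uniformly, and $\lim u_k$ is not of class $C^\alpha$ in any neighborhood of the origin.
\end{enumerate}
\end{theorem}

If only \eqref{det} is required, the solutions can be worse.

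\begin{theorem}\label{degenerate}
Let $n\ge3$, $\frac14<\alpha<1$ and $p>2$. There are $\lambda,\Lambda>0$ and $\phi_k,u_k\in C^\infty(B_1)$ such that $\phi_k$ is convex and satisfies \eqref{det}, $\calL_{\phi_k}u_k=0$, both sequences converge uniformly, $\lim\phi_k$ is strictly convex, and $\lim u_k$ is neither $C^\alpha$ nor $W^{1,p}$ in any neighborhood of the origin.
\end{theorem}

The thresholds $\frac12$, $\frac14$ and $2$ are optimal. To state the matching estimates we use the standard normalization:
\medskip

\noindent$(\bH)$\quad{\it $\Omega$ is a convex domain with $B_1\subset\Omega\subset B_n$, and $\phi\in C(\overline\Omega)\cap C^\infty(\Omega)$ is a convex function which satisfies \eqref{det} in $\Omega$ and vanishes on $\partial\Omega$.}
\medskip

\noindent For $0<s<1$ we put $\Omega_s:=\{\phi<(1-s)\min_\Omega\phi\}$.

\begin{theorem}\label{estimates}
Assume $(\bH)$ with $n\ge2$, and let $u\in C^\infty(\Omega)$ solve $\calL_\phi u=f$. Let $0<s<s_1<1$, $0<\gamma\le1$, and suppose that $|D\phi(x)-D\phi(y)|\le \Gamma|x-y|^\gamma$ in $\Omega_{s_1}$. Then
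\begin{equation}\label{W1p}
\|Du\|_{L^p(\Omega_s)}\le C\big(\|u\|_{L^\infty(\Omega)}+\|f\|_{L^2(\Omega)}\big)\qquad\text{for } 2\le p<2(1+\gamma).
\end{equation}
If $n=3$, then also
\begin{equation}\label{holder}
\|u\|_{C^{(1+\gamma)/4}(\Omega_s)}\le C\big(\|u\|_{L^\infty(\Omega)}+\|f\|_{L^2(\Omega)}\big).
\end{equation}
The constants depend only on $n,\lambda,\Lambda,s,s_1,\gamma,\Gamma$, and on $p$ in \eqref{W1p}.
\end{theorem}

By Caffarelli's theorem \cite{C2}, the assumption on $D\phi$ follows from $(\bH)$, with some $\gamma=\gamma(n,\lambda,\Lambda)>0$ and $\Gamma=\Gamma(n,\lambda,\Lambda,s_1)$. So \eqref{det} alone gives a $W^{1,2+\varepsilon}$ estimate in all dimensions and a $C^{1/4+\varepsilon}$ estimate in dimension three. For comparison, the energy inequality combined with the $W^{2,1+\varepsilon}$ estimates of \cite{DFS,Sc} gives only $Du\in L^{1+\varepsilon}$.

Under \eqref{hess} one can take $\gamma=1$. Applying \eqref{holder} on large sections then shows that an entire solution of $\calL_\phi u=0$ in $\R^3$ with $u=o(|x|^{1/2})$ is constant. Thus the range of $\alpha$ in Theorem~\ref{main}(a) cannot be extended below $\frac12$.

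The following table lists the supremum of the exponents for which an interior estimate for $\calL_\phi u=0$ holds whatever $\lambda$ and $\Lambda$ are. The column $n=2$ is due to \cite{WZ}.
\[
\begin{array}{l|ccc}
 & n=2 & n=3 & n\ge4\\ \hline
C^{0,\alpha}\text{ under \eqref{det}} & 1 & 1/4 & 0\\
C^{0,\alpha}\text{ under \eqref{hess}} & 1 & 1/2 & 0\\
W^{1,p}\text{ under \eqref{det}} & \infty & 2 & 2
\end{array}
\]

We now describe the proofs. The examples of Meyers and Safonov are homogeneous functions, and Theorem~\ref{main} cannot be obtained in that way. Indeed, if $\phi$ satisfies \eqref{hess}, is smooth off the origin and is homogeneous of degree two, then separation of variables leads to Hilbert's operator on the sphere. Its spectral gap is a form of the Brunn--Minkowski inequality (see \cite{KM}), and it excludes homogeneous solutions of degree in $(0,1)$.

Our potentials are self-similar only under a discrete group. The building block is a perturbation of $|x|^2/2$ which is again quadratic on a very flat ellipsoid, a section of height $h$. A solution which looks like $x_1^2-x_2^2$ from outside still has oscillation $h^{1-n/4}$ on this section. We place a copy of the block inside the ellipsoid and repeat. This gives Theorem~\ref{degenerate}; the use of an anisotropic scaling that preserves the determinant goes back to X.-J.~Wang \cite{W}. For Theorem~\ref{main} we permute the axes cyclically at each step, so that the eccentricities cancel after $n$ steps. The permutation destroys the sign structure of the solution, and we recover its slow decay from the spectrum of a transfer operator.

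Theorem~\ref{estimates} starts from an integral identity of the kind used in Bochner type proofs of the Alexandrov--Fenchel inequality, see \cite{SvH}. The identity controls $D^2u$ only relative to $D^2\phi$, and for a rough potential this does not directly bound the distance from $u$ to affine functions. We therefore deform the potential until it is quadratic on a given family of small sections. A duality argument, based on the same identity, shows that the solution moves very little during the deformation.

Section~\ref{prelim} collects facts about sections and proves the integral identity. Section~\ref{sec:estimates} contains the proof of Theorem~\ref{estimates}. The examples are constructed in Section~\ref{sec:examples}, which is independent of Section~\ref{sec:estimates}.

\section{Preliminary results}\label{prelim}

\subsection{Sections and regularized maxima}
We write $B_r$ for the ball of radius $r$ centered at the origin. The section of $\phi$ with center $x$ and height $h$ is
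\[
S(x,h):=\{y\in\Omega:\ \phi(y)<\phi(x)+D\phi(x)\cdot(y-x)+h\}.
\]
An affine map $T$ normalizes a bounded open convex set $S$ if $B_1\subset T(S)\subset B_n$. Such a map exists by John's lemma. The next lemma is standard, see \cite{C1,GH} and \cite[Chapter 3]{G}. Part (iii) is the engulfing property applied twice, and (iv) is a consequence of Aleksandrov's maximum principle.

\begin{lemma}\label{sections}
Assume $(\bH)$ and let $0<s<s'<1$. There are positive constants $c,C,b,h_0$ and $\theta>1$, depending only on $n,\lambda,\Lambda,s,s'$, such that the following hold for $x,x'\in\Omega_s$ and $h\le h_0$.
\begin{enumerate}
\item[(i)] $\dist(\Omega_s,\partial\Omega_{s'})\ge c$, and $|\phi|+|D\phi|\le C$ in $\Omega_{s'}$.
\item[(ii)] $S(x,h)\Subset\Omega_{s'}$, $\diam S(x,h)\le Ch^b$, and $ch^{n/2}\le|S(x,h)|\le Ch^{n/2}$.
\item[(iii)] If $S(x,h)$ meets $S(x',h)$, then $S(x,h)\subset S(x',\theta h)$.
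\item[(iv)] If $T$ normalizes $S(x,h)$, then $\dist\big(T(S(x,h/4)),\partial T(S(x,h))\big)\ge c$.
\end{enumerate}
\end{lemma}

Fix a smooth even convex function $m$ on $\R$ with $m(t)=|t|/2$ for $|t|\ge1$, and define
\[
{\max}_\varepsilon(\psi_1,\psi_2):=\frac{\psi_1+\psi_2}2+\varepsilon\, m\Big(\frac{\psi_1-\psi_2}\varepsilon\Big).
\]
This function lies between $\max(\psi_1,\psi_2)$ and $\max(\psi_1,\psi_2)+\varepsilon/2$. It equals $\max(\psi_1,\psi_2)$ where $|\psi_1-\psi_2|\ge\varepsilon$. If $\psi_1,\psi_2$ are smooth, then at each point its Hessian is bounded below by a convex combination of $D^2\psi_1$ and $D^2\psi_2$.

\subsection{An integral identity}
In this subsection $\phi$ is any smooth function with $D^2\phi>0$ on a convex open set $U$, and $g:=\det D^2\phi$. We set
\[
D^2_\phi u:=(D^2\phi)^{-1/2}D^2u\,(D^2\phi)^{-1/2},
\]
so that $\calL_\phi u=g\trace D^2_\phi u$. Matrices carry the Hilbert--Schmidt norm $|\cdot|$. For a symmetric matrix $H$, let $\Phi'[H]$ be the derivative at $t=0$ of the cofactor matrix of $D^2\phi+tH$. With $A=D^2\phi$,
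\[
\Phi'[H]=g\,\big(\trace(A^{-1}H)A^{-1}-A^{-1}HA^{-1}\big).
\]
Hence $\Phi'[H]\ge0$ if $H\ge0$, and $\Phi'[D^2\phi]=(n-1)\Phi$. Also, $\trace(\Phi'[H]H')$ is symmetric in $H$ and $H'$.

\begin{lemma}\label{identity}
Let $u\in C^\infty(U)$ and $v\in W^{2,2}_{loc}(U)$. For $\eta\in C_c^\infty(U)$,
\begin{equation}\label{id}
\begin{split}
\int\Phi'[D^2\eta]Du\cdot Dv&=-\int v\trace(\Phi'[D^2\eta]D^2u)\\
&=\int\eta g\,\big(\trace(D^2_\phi u\,D^2_\phi v)-\trace D^2_\phi u\,\trace D^2_\phi v\big).
\end{split}
\end{equation}
If $\eta\in C_c(U)$ is nonnegative and $K\phi-\eta$ is convex for some $K>0$, then
\begin{equation}\label{L2}
\int\eta g\,|D^2_\phi v|^2\le\int\eta\,\frac{(\calL_\phi v)^2}{g}+(n-1)K\int_U\Phi Dv\cdot Dv .
\end{equation}
\end{lemma}

\begin{proof}
Cofactor matrices of Hessians are divergence free, and therefore so are $\Phi'[D^2\eta]$ and $\Phi'[D^2u]$. This gives the first equality in \eqref{id}. For the second, write the integrand as $-v\trace(\Phi'[D^2u]D^2\eta)$ and integrate by parts twice.

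It suffices to prove \eqref{L2} for smooth $v$, with the last integral taken over a compact neighborhood of the support of $\eta$. The mollifications $\eta_\varepsilon$ of $\eta$ satisfy $D^2\eta_\varepsilon\le(K+o(1))D^2\phi$, so $\Phi'[D^2\eta_\varepsilon]\le(n-1)(K+o(1))\Phi$. Apply \eqref{id} with $u=v$ and $\eta_\varepsilon$, and let $\varepsilon\to0$.
\end{proof}

\section{Gradient and H\"older estimates}\label{sec:estimates}

In this section we assume $(\bH)$, and $u\in C^\infty(\Omega)$ solves $\calL_\phi u=f$ with
\[
\|u\|_{L^\infty(\Omega)}+\|f\|_{L^2(\Omega)}\le1 .
\]
Given $s<s_1$, fix $s_1<s_2<s_3<1$ depending only on $s_1$. In Subsection~\ref{sub:affine} constants depend only on $n,\lambda,\Lambda,s,s_1$. The height $h_0$ is such a constant, and we decrease it when needed.

\subsection{Approximation by affine functions}\label{sub:affine}
For $x\in\Omega_s$ and $h\le h_0$, let
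\[
\omega(x,h):=\min_{\ell\text{ affine}}\frac1{|S(x,h)|}\int_{S(x,h)}|u-\ell| .
\]

\begin{proposition}\label{affine}
Let $h\le h_0$, and let $x_1,\dots,x_N\in\Omega_s$ be such that the sections $S_j:=S(x_j,h)$ are pairwise disjoint. Then
\[
\sum_j|S_j|\,\omega(x_j,h/4)^2\le Ch^2 .
\]
\end{proposition}

\begin{proof}
{\bf Step 1: deformation of the potential.}
Let $S_j':=S(x_j,h/4)$. Let $\ell_j$ be the tangent plane of $\phi$ at $x_j$, and let $T_j$ normalize $S_j$, with linear part $A_j$. Put
\[
q_j:=\ell_j+\frac h2+\frac h{8n^2}|T_jx|^2 .
\]
Then $h/2\le q_j-\ell_j\le5h/8$ in $S_j$, and $\det D^2q_j\ge c$ by Lemma~\ref{sections}(ii). Define $\phi_1:={\max}_{h/8}(\phi,q_j)$ in each $S_j$, and $\phi_1:=\phi$ elsewhere. We have $\phi_1=q_j$ in $S_j'$ and $\phi_1=\phi$ near $\partial S_j$. Thus $\eta:=\phi_1-\phi$ is smooth, has compact support in $\bigcup S_j$, and satisfies $0\le\eta\le h$.

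For $0\le t\le1$ let $\phi_t:=\phi+t\eta$. This function has positive definite Hessian, and the concavity of $\det^{1/n}$ gives
\[
g_t:=\det D^2\phi_t\ge c .
\]
No upper bound for $g_t$ will be used. Let $U:=\Omega_{s_3}$, which is a smooth domain. Denote by $\Phi_t$ the cofactor matrix of $D^2\phi_t$, and write $\calE_t(v):=\int_U\Phi_tDv\cdot Dv$. Let $u_t$ solve
\[
\calL_{\phi_t}u_t=f\ \text{ in }U,\qquad u_t=u\ \text{ on }\partial U .
\]
Then $u_0=u$, and $u_t$ is smooth in $(x,t)\in\overline U\times[0,1]$.

\medskip
{\bf Step 2: a bound uniform in $t$.} We claim that
\begin{equation}\label{uniform}
\int_{\Omega_{s_1}}g_t\,|D^2_{\phi_t}u_t|^2\le C .
\end{equation}
We first bound the energy. For $s'<1$, the integral of $\trace\Phi\le\det(D^2\phi+I)$ over $\Omega_{s'}$ is at most the measure of the image of $\Omega_{s'}$ under $x\mapsto D\phi(x)+x$. It is therefore bounded by Lemma~\ref{sections}(i). Testing the equation with $u$ times the square of a cutoff function, we get $\calE_0(u)\le C$. Take a smooth $\chi$ with $\chi=0$ in $\Omega_{s_1}$, $\chi=1$ outside $\Omega_{s_2}$, and $|\chi|+|D\chi|\le C$. Then $\calE_t(\chi u)=\calE_0(\chi u)\le C$.

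The function $w:=1-\phi_t$ satisfies $1\le w\le C$ and $-\calL_{\phi_t}w=ng_t\ge c$ in $U$. Multiplying by $z^2/w$ and integrating by parts yields $\int_Uz^2\le C\calE_t(z)$ for $z\in W^{1,2}_0(U)$. For $z=u_t-\chi u$ the equation gives
\[
\calE_t(z)\le\|f\|_{L^2}\|z\|_{L^2}+\calE_t(\chi u)^{1/2}\calE_t(z)^{1/2}\le C\calE_t(z)^{1/2}.
\]
Hence $\calE_t(u_t)\le C$.

Next let $\psi$ be the supremum of the tangent planes of $\phi$ at points of $\Omega\setminus\Omega_{s_2}$. It is convex, $-C\le\psi\le\phi$, and $\psi=\phi$ outside $\Omega_{s_2}$. If $x\in\Omega_{s_1}$ and $y\in\partial\Omega_{s_2}$, then $x\notin S(y,c)$ by Lemma~\ref{sections}(i) and (ii). This means that
\[
\phi(x)-\phi(y)-D\phi(y)\cdot(x-y)\ge c .
\]
The left hand side increases as $y$ moves away from $x$ along a ray. So $\phi-\psi\ge c$ in $\Omega_{s_1}$. Now \eqref{uniform} follows from \eqref{L2} for the potential $\phi_t$, with weight $\phi_t-\psi$ and $K=1$.

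\medskip
{\bf Step 3: the solution moves little.}
Let $d:=u_1-u$, let $d_j$ be the mean of $d$ on $S_j'$, and put
\[
a_j:=\frac1{|S_j'|}\int_{S_j'}|d-d_j|,\qquad \Sigma:=\sum_ja_j^2|S_j'| .
\]
We claim that $\Sigma\le Ch^2$. Define $F$ on $S_j'$ as $a_j\,\mathrm{sign}(d-d_j)$ minus the mean of this function on $S_j'$, and let $F=0$ outside $\bigcup S_j'$. Then $|F|\le2a_j$ on $S_j'$, $\int_{S_j'}F=0$, and $\int Fd=\Sigma$.

For $0<t\le1$, let $v\in W^{2,2}(U)\cap W^{1,2}_0(U)$ solve $\calL_{\phi_t}v=F$. The convex set $T_j(S_j')\subset B_n$ has measure at least $c$. The Poincar\'e inequality on it gives
\[
\calE_t(v)=-\int Fv\le C\sum_ja_j\int_{S_j'}|(A_j^{-1})^{T}Dv| .
\]
Moreover,
\[
|(A_j^{-1})^{T}Dv|^2\le C\trace\big((A_j^{-1})^{T}D^2\phi_t\,A_j^{-1}\big)\ \Phi_tDv\cdot Dv .
\]
The trace is the Laplacian of $(\phi_t-\ell_j)\circ T_j^{-1}$, evaluated at $T_jx$. This function is convex on $T_j(S_j)$ with values in $[0,h]$. By Lemma~\ref{sections}(iv) and the divergence theorem, the integral of the trace over $S_j'$ is at most $Ch|S_j'|$. By the Cauchy--Schwarz inequality we get $\calE_t(v)\le C(h\Sigma)^{1/2}\calE_t(v)^{1/2}$, that is, $\calE_t(v)\le Ch\Sigma$.

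Since $\phi_t/t-\eta=\phi/t$ is convex, \eqref{L2} with $K=1/t$ yields
\begin{equation}\label{dual}
\int\eta g_t\,|D^2_{\phi_t}v|^2\le Ch\int F^2+\frac Ct\,\calE_t(v)\le\frac{Ch\Sigma}t .
\end{equation}
The derivative $\dot u_t=\partial_tu_t$ vanishes on $\partial U$ and solves $\calL_{\phi_t}\dot u_t=-\trace(\Phi_t'[D^2\eta]D^2u_t)$. Using \eqref{id}, then \eqref{uniform} with $\eta\le h$, and \eqref{dual}, we obtain
\[
\int F\dot u_t=\int v\,\calL_{\phi_t}\dot u_t\le C\int\eta g_t\,|D^2_{\phi_t}u_t|\,|D^2_{\phi_t}v|\le Ch\,\Sigma^{1/2}\,t^{-1/2}.
\]
Integration over $0<t<1$ gives $\Sigma\le Ch\Sigma^{1/2}$, which proves the claim.

\medskip
{\bf Step 4: conclusion.}
In $S_j'$ we have $D^2\phi_1=hA_j^TA_j/(4n^2)$. So the Hessian of $u_1\circ T_j^{-1}$ has norm $h|D^2_{\phi_1}u_1|/(4n^2)$ at corresponding points. Applying the Poincar\'e inequality twice on $T_j(S_j')$, we find
\[
\omega(x_j,h/4)\le a_j+Ch\Big(\frac1{|S_j'|}\int_{S_j'}|D^2_{\phi_1}u_1|^2\Big)^{1/2}.
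\]
The proposition follows from Step 3 and \eqref{uniform}, because $|S_j|\le C|S_j'|$.
\end{proof}

\begin{corollary}\label{omega}
For $h\le h_0$ we have
\[
\|\omega(\cdot,h)\|_{L^2(\Omega_s)}\le Ch\qquad\text{and}\qquad\sup_{\Omega_s}\omega(\cdot,h)\le \min\{1,Ch^{1-n/4}\}.
\]
\end{corollary}

\begin{proof}
We prove the bounds for $\omega(\cdot,h/4)$. The second one follows from $|u|\le1$ and Proposition~\ref{affine} with $N=1$.

For the first, choose points $x_1,x_2,\dots$ successively. Among the points $x\in\Omega_s$ for which $S(x,h)$ is disjoint from the sections already chosen, take $x_j$ such that $\omega(x_j,h/4)$ is at least half of the supremum. The process stops, by the volume bound. For $x\in\Omega_s$, let $j$ be the first index such that $S(x,h)$ meets $S(x_j,h)$. Then $\omega(x,h/4)\le2\omega(x_j,h/4)$ and $x\in S(x_j,\theta h)$. Hence
\[
\int_{\Omega_s}\omega(x,h/4)^2dx\le4\sum_j|S(x_j,\theta h)|\,\omega(x_j,h/4)^2\le Ch^2. \qedhere
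\]
\end{proof}

\subsection{$W^{1,p}$ and H\"older estimates}

\begin{proof}[Proof of Theorem~\ref{estimates}]
Let $\sigma:=1/(1+\gamma)$. By the assumption on $D\phi$, the section $S(x,h)$ contains the ball of radius $ch^\sigma$ centered at $x$. Let $\ell_{x,h}$ be a minimizer in the definition of $\omega(x,h)$. On a bounded convex domain, the supremum of $|\ell|$ for an affine function $\ell$ is at most $C(n)$ times its mean. Therefore
\begin{equation}\label{telescope}
|(\ell_{x,h}-\ell_{x,h/2})(x)|+h^\sigma|D\ell_{x,h}-D\ell_{x,h/2}|\le C\big(\omega(x,h)+\omega(x,h/2)\big),
\end{equation}
and $|D\ell_{x,h}|\le C$ for $h_0/2\le h\le h_0$. Since $u$ and $\phi$ are smooth and $D^2\phi>0$, the function $\ell_{x,h}$ converges to the tangent plane of $u$ at $x$ as $h\to0$. With $h_k=2^{-k}h_0$ we conclude that
\[
|Du(x)|\le C+C\sum_{k\ge0}h_k^{-\sigma}\omega(x,h_k).
\]
By Corollary~\ref{omega}, $\|\omega(\cdot,h)\|_{L^p(\Omega_s)}\le Ch^{2/p}$ for $p\ge2$. The series converges in $L^p$ when $2/p>\sigma$, and \eqref{W1p} follows.

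Now let $n=3$, so that $\omega(x,h)\le Ch^{1/4}$. Summing \eqref{telescope} over smaller and over larger heights, and using $\sigma\ge\frac12$, we get
\[
|u(x)-\ell_{x,h}(x)|\le Ch^{1/4},\qquad|D\ell_{x,h}|\le Ch^{1/4-\sigma}.
\]
Let $x\ne y$ be points of $\Omega_s$ with $|x-y|$ small, and define $h$ by $2|x-y|=ch^\sigma$. Then $y\in S(x,h)\subset S(y,\theta h)$, so $|\ell_{x,h}-\ell_{y,\theta h}|\le Ch^{1/4}$ in $S(x,h)$. Consequently
\[
|u(x)-u(y)|\le Ch^{1/4}+|D\ell_{x,h}|\,|x-y|\le Ch^{1/4}\le C|x-y|^{(1+\gamma)/4}.
\]
Since $|u|\le 1$, this proves \eqref{holder}.
\end{proof}

\section{Construction of the examples}\label{sec:examples}

Until Subsection~\ref{sub:proofs} we assume $n\in\{3,4\}$. The constants $c$ and $C$ are absolute unless stated otherwise. We write $x=(y,z)\in\R^2\times\R^{n-2}$ and $y=(\rho\cos\vartheta,\rho\sin\vartheta)$, and we set
\[
q_1(x):=x_1^2-x_2^2=\rho^2\cos2\vartheta,\qquad W:=\{|x_2|<x_1\}.
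\]
A function is called even if it is even in each variable.

\subsection{The building block}
For $0<h\le1/16$ put
\[
\delta:=h^{1-n/4},\qquad E:=\diag(\delta,\delta,h,\dots,h).
\]
Note that $\det E=h^{n/2}$.

\begin{lemma}\label{block}
There is $\Psi\in C^\infty(\R^n)$ with $D^2\Psi>0$, depending only on $|y|$ and $|z|$, with the following properties.
\begin{enumerate}
\item[(a)] $\Psi(x)=\frac12|x|^2-10$ for $|x|\ge12$, and $\Psi(Ex)=\frac h2|x|^2$ for $|x|\le2$.
\item[(b)] If $u$ is even and $\calL_\Psi u=0$ in $B_{16}$, then $\osc_{B_1}(u\circ E)\le C\delta\osc_{B_{16}}u$.
\item[(c)] Let $L\ge4$, and let $u\in C(\overline B_L)$ solve $\calL_\Psi u=0$ in $B_L$ with $u\ge q_1$ on $\partial(W\cap B_L)$. Then $u(tEe_1)\ge cL^{-2}\delta\,t^2$ for $0<t<2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth function $k$ on $[0,\infty)$ with $k(t)=t^2/2$ for $t\le2$, $k''>0$ and $k'\le3$. Define
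\[
F(\rho):=h\,k(\rho/\delta),\qquad G(z):=h\,k(|z|/h),\qquad\Psi:={\max}_1\Big(F+G,\ \frac{|x|^2}2-10\Big).
\]
Then $D^2\Psi>0$. Since $0\le F+G\le5|x|$, we have $\Psi=F+G$ in $B_4$ and $\Psi=\frac12|x|^2-10$ outside $B_{12}$. This gives (a).

To prove (b), we may assume $|u|\le1$ in $B_{16}$. Use \eqref{id} with $v=u$ and a nonnegative $\eta\in C_c^\infty(B_{15})$ equal to $1$ on $B_{13}$. The left hand side involves only the annulus $B_{15}\setminus B_{13}$. There $D^2\Psi=I$, and $|Du|\le C$ because $u$ is harmonic in $B_{16}\setminus\overline B_{12}$. In $E(B_2)$ we have $D^2\Psi=hE^{-2}$, whose determinant is $1$. Thus
\[
h^{n/2-2}\int_{B_2}|D^2(u\circ E)|^2=\int_{E(B_2)}|D^2_\Psi u|^2\le C .
\]
The function $u\circ E$ is harmonic in $B_2$ and its gradient vanishes at the origin. Since $h^{2-n/2}=\delta^2$, we obtain (b).

We prove (c) with two barriers. The first is the polynomial $\rho^2q_1=\rho^4\cos2\vartheta$. Let $e_\rho,e_\vartheta$ be the radial and angular unit vectors in the $y$-plane. By rotational symmetry, $e_\vartheta$ is an eigenvector of $D^2\Psi$. The pure second derivative of $\rho^4\cos2\vartheta$ in the direction $e_\vartheta$ is $(4\rho^2-4\rho^2)\cos2\vartheta=0$. Its Hessian restricted to $e_\vartheta^\perp$ is $12\rho^2\cos2\vartheta\ e_\rho\otimes e_\rho$. Hence $\calL_\Psi(\rho^2q_1)\ge0$ in $W$, and the maximum principle gives
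\begin{equation}\label{first-barrier}
u\ge L^{-2}\rho^2q_1\quad\text{in }W\cap B_L .
\end{equation}

For the second barrier, let $v$ be the solution of
\[
(k'v')'=4k''v/t,\qquad v(t)=t^2\ \text{ for }t\le2 .
\]
Then $v$ and $J:=k'v'$ are positive and increasing. For $t\ge2$ we have $v'\le J(t)/2$ on $[0,t]$, so $v(t)\le tJ(t)/2$ and $J'\le2k''J$. As $k'$ is bounded, so is $J$, and $v(t)\le Ct$. Put $V(\rho):=\delta\,v(\rho/\delta)$. Then
\[
V\le C\rho,\qquad V=\rho^2/\delta\ \text{ for }\rho\le2\delta,\qquad(F'V')'=4F''V/\rho .
\]
The last equation says that $V\cos2\vartheta$ solves the linearized Monge--Amp\`ere equation in the plane with potential $F(|y|)$.

In the cylinder $Z:=\{\rho<2,\ |z|<2\}\subset B_4$, consider the smooth function
\[
w:=(1+F-G)\,V\cos2\vartheta .
\]
Since $\Psi=F+G$ in $Z$ and $n\le4$,
\[
\trace\big((D^2\Psi)^{-1}D^2w\big)=\Big((4-n)V+\frac{2F'V'}{F''}\Big)\cos2\vartheta\ge0\quad\text{in }W\cap Z .
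\]
In $Z$ we have $F\le6h^{n/4}\le1$, and for $|z|=2$ we have $G\ge4-2h\ge2$. So on the boundary of $W\cap Z$ we have $w\le0$ where $|z|=2$, $w\le Cq_1$ where $\rho=2$, and $w=0$ on $\partial W$. By \eqref{first-barrier} and the maximum principle, $u\ge cL^{-2}w$ in $W\cap Z$. Finally, $w(tEe_1)\ge V(t\delta)=\delta t^2$ for $0<t<2$.
\end{proof}

\subsection{Nested potentials}
Fix $R\ge24$ with the following property: every function which is harmonic in $\{12<|x|<R^2\}$ and has absolute value at most $1$ has oscillation at most $\frac12$ on $\partial B_R$. Such an $R$ exists by scaling and compactness, because bounded harmonic functions in $\R^n\setminus\{0\}$ are constant.

Let $0<\tau\le R^{-2}$ be a small number, to be chosen independently of $h$. Let $P$ be either the identity or the cyclic permutation $P(x_1,\dots,x_n)=(x_2,\dots,x_n,x_1)$. Set
\[
M:=\tau EP,\qquad\kappa:=\tau^2h,\qquad \pi(x):=\tau^2\Psi(x/\tau)-\frac{|x|^2}2+10\tau^2 .
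\]
Then $|Mx|\le\tau|x|$, $(\det M)^2=\kappa^n$, and $\pi$ is supported in $\overline B_{12\tau}$. For $k\ge0$ define the smooth even functions
\[
\phi_k(x):=\frac{|x|^2}2+\sum_{j=0}^{k-1}\kappa^j\pi(M^{-j}x).
\]
They converge uniformly to a function $\phi_\infty$. For $j<k$ we have $\phi_k=\phi_j$ outside $M^j(B_{12\tau})$. By Lemma~\ref{block}(a),
\begin{equation}\label{recursion}
\phi_k(Mx)=\kappa\,\phi_{k-1}(x)+10\tau^2\qquad\text{for }|x|\le2,\ k\ge1 .
\end{equation}
By induction, every value of $D^2\phi_k$ has the form $\kappa^j(M^{-j})^THM^{-j}$, where $j\ge0$ and $H$ is a value of $D^2\Psi$. The values of $D^2\Psi$ form a compact set of positive definite matrices. It follows that
\begin{equation}\label{pinched}
\phi_k\text{ is convex and satisfies \eqref{det}, with $\lambda,\Lambda$ independent of $k$}.
\end{equation}
If $P$ is cyclic, then $(EP)^n=(\det E)I$, so $M^n=\kappa^{n/2}I$. In this case $\kappa^j(M^{-j})^THM^{-j}$ is periodic in $j$, and
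\begin{equation}\label{pinched-hess}
\phi_k\text{ satisfies \eqref{hess}, with $\Lambda$ independent of $k$}.
\end{equation}

For $b\in C(\partial B_1)$, let $u_k\in C^\infty(B_1)\cap C(\overline B_1)$ be the solution of
\[
\calL_{\phi_k}u_k=0\ \text{ in }B_1,\qquad u_k=b\ \text{ on }\partial B_1 .
\]
The constants $\lambda,\Lambda$ depend on $h$, so we need a comparison of these solutions which does not involve them.

\begin{lemma}\label{inclusion}
Let $b$ be real, $0\le j<k$, and $Q:=M^j(B_{R\tau})$. Then
\[
\sup_{B_1}|u_j-u_k|\le4\min\big\{\osc_Qu_j,\ \osc_Qu_k\big\}.
\]
\end{lemma}

\begin{proof}
Let $K:=M^j(\overline B_{12\tau})$ and $e:=u_j-u_k$. Then $\calL_{\phi_j}e=0$ in $B_1\setminus K$, and $e=0$ on $\partial B_1$. Both operators are in divergence form and equal the Laplacian near $\partial B_1$. So $u_j$ and $u_k$ have zero flux through $\partial B_r$ for $r$ near $1$, and their means on these spheres are constant. Thus $e$ has mean zero on these spheres. By the strong maximum principle, $e$ cannot have a strict sign on $\partial K$, so it vanishes somewhere on $\partial K$. With $a:=\osc_Ke$, it follows that $|e|\le a$ in $K$, and then in all of $B_1$.

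By \eqref{recursion}, $e\circ M^j$ is harmonic in $\{12\tau<|x|<1\}$. The choice of $R$ gives $\osc_{\partial Q}e\le a/2$. Let $o$ be the smaller of $\osc_Qu_j$ and $\osc_Qu_k$. Both oscillations are attained on $\partial Q$, so the larger one is at most $o+a/2$. Hence $a\le2o+a/2$, that is, $a\le4o$.
\end{proof}

From now on $b$ is even. Then $u_0$ is an even harmonic function, and Lemma~\ref{inclusion} with $j=0$ gives, for all $k$,
\begin{equation}\label{decay}
\osc_{B_{R\tau}}u_k\le9\osc_{B_{R\tau}}u_0\le C\tau^2\osc_{\partial B_1}b .
\end{equation}
We take $\tau$ so small that $C\tau^2\le\frac12$. By \eqref{recursion}, $u_k\circ M$ is a solution for the potential $\phi_{k-1}$. Iterating \eqref{decay}, we get $\osc_{M^j(B_1)}u_k\le2^{-j}\osc b$ for $j\le k$. Lemma~\ref{inclusion} then shows that $u_k$ converges uniformly in $\overline B_1$. We denote the limit by $\calS b$.

The function $u=\calS b$ is smooth in $B_1\setminus\{0\}$ and solves $\calL_{\phi_\infty}u=0$ there. Lemma~\ref{inclusion} remains valid with $u$ in place of $u_k$. Also, by \eqref{recursion} and the maximum principle,
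\begin{equation}\label{semigroup}
u\circ M=\calS\big((u\circ M)|_{\partial B_1}\big)\quad\text{in }\overline B_1 .
\end{equation}
We extend $\calS$ to complex valued data by linearity.

\subsection{The transfer operator}

\begin{proposition}\label{eigen}
There is an absolute constant $\tau>0$ with the following property. For every $0<h\le1/16$ and either choice of $P$, there are $\mu\in\mathbb C$ and a complex valued function $u=\calS b\not\equiv0$ such that
\[
u(Mx)=\mu\,u(x)\ \text{ in }\overline B_1,\qquad c\tau^2\delta\le|\mu|\le C\tau^2\delta<1 .
\]
\end{proposition}

\begin{proof}
Let $X$ be the space of even continuous complex functions on $\partial B_1$ with mean zero, with the supremum norm. Define $\calT b\in X$ as the restriction of $(\calS b)\circ M$ to $\partial B_1$ minus its mean. Define $\calT_1b$ in the same way with $u_1$ in place of $\calS b$. The operator $\calT$ is compact, because $(\calS b)\circ M$ is harmonic in $\{\frac12<|x|<2\}$. Let $\Pi$ be the $L^2(\partial B_1)$ orthogonal projection of $X$ onto
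\[
Y:=\Big\{\sum_ib_ix_i^2:\ \sum_ib_i=0\Big\},
\]
the space of even spherical harmonics of degree two. In this proof, constants are independent of $\tau$ and $h$.

\medskip
{\bf Claim 1.} $\|\calT_1\|\le C\tau^2\delta$ and $\|\calT-\calT_1\Pi\|\le C\tau^4\delta$.

Let $b\in X$ be real with $|b|\le1$. The function $u_1(\tau x)$ is a solution for the potential $\Psi$. So Lemma~\ref{block}(b) and \eqref{decay} give
\[
\osc_{B_1}(u_1\circ M)\le C\delta\osc_{B_{R\tau}}u_0\le C\tau^2\delta .
\]
If $\Pi b=0$, then $u_0$ vanishes to fourth order at the origin, and the right hand side improves to $C\tau^4\delta$. Thus $\|\calT_1\|\le C\tau^2\delta$ and $\|\calT_1-\calT_1\Pi\|\le C\tau^4\delta$. Next, $u_1\circ M$ is even and harmonic in $B_1$. By Lemma~\ref{inclusion} with $j=1$,
\[
\sup_{B_1}|\calS b-u_1|\le4\osc_{B_{R\tau}}(u_1\circ M)\le C\tau^2\osc_{B_1}(u_1\circ M)\le C\tau^4\delta .
\]
This proves Claim 1.

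\medskip
{\bf Claim 2.} If $\tau$ is small, the spectral radius of $\calT_1\Pi$ is at least $c_0\tau^2\delta$, with $c_0>0$ absolute.

The nonzero eigenvalues of $\calT_1\Pi$ are those of $\Pi\calT_1|_Y$. For $q\in Y$ we have $\Pi\calT_1q=(\mathcal Dq)\circ P$. Here $\mathcal Dq$ is the quadratic term in the Taylor expansion at the origin of the harmonic function $u_1(\tau Ex)$, where $u_1$ has boundary values $q$. A basis of $Y$ is given by
\[
q_1,\qquad q_2:=(n-2)|y|^2-2|z|^2,\qquad\text{and, if $n=4$,}\quad q_3:=x_3^2-x_4^2 .
\]
The map $\mathcal D$ commutes with the exchange of $x_1$ and $x_2$, and for $n=4$ with the exchange of $x_3$ and $x_4$. The $q_i$ have different parities under these exchanges. Hence $\mathcal Dq_i=d_iq_i$ with $d_i\in\R$. The solution with boundary values $q_3$ vanishes on $\{q_3=0\}$ by symmetry, and is therefore nonnegative on $\{q_3>0\}$. So $d_3\ge0$.

We next show that
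\begin{equation}\label{d1}
d_1\ge c\tau^2\delta .
\end{equation}
Take $b=q_1$, so that $u_0=q_1$, and let $e:=u_1-q_1$. By Lemma~\ref{inclusion}, $|e|\le C\tau^2$. The function $e$ is harmonic in $\{12\tau<|x|<1\}$, and by symmetry it vanishes on the two hyperplanes $x_1=\pm x_2$. If $24\le L\le1/(2\tau)$, the interior estimates for $De$ and $D^2e$ therefore give
\[
|e|\le C(L\tau)^{-2}\,|q_1|\,\sup|e|\le CL^{-2}|q_1|\quad\text{on }\partial B_{L\tau}.
\]
Fix $L\ge24$ with $CL^{-2}\le\frac12$, and assume $\tau\le1/(2L)$. Then Lemma~\ref{block}(c) applies to $2\tau^{-2}u_1(\tau x)$ and gives $u_1(t\tau Ee_1)\ge c\tau^2\delta t^2$. Since $u_1$ and $Du_1$ vanish at the origin, \eqref{d1} follows.

If $P=I$, this proves the claim. Let $P$ be cyclic. Composition with $P$ shifts the coefficient vector $(b_1,\dots,b_n)$ cyclically, and the coefficient vectors of the $q_i$ are orthogonal. In the basis $(q_i)$, the diagonal entries of the shift are $-\frac12,-\frac12$ for $n=3$, and $-\frac12,0,-\frac12$ for $n=4$.

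For $n=4$, the trace of $\Pi\calT_1|_Y$ is thus $-(d_1+d_3)/2$, and some eigenvalue has modulus at least $d_1/6$. For $n=3$, the trace is $-(d_1+d_2)/2$ and the determinant is $d_1d_2$. If $|d_2|\le d_1/2$, the trace has modulus at least $d_1/4$. Otherwise the determinant has modulus at least $d_1^2/2$. In all cases some eigenvalue has modulus at least $d_1/8$, and Claim 2 is proved.

\medskip
Now let $A_t:=(\tau^2\delta)^{-1}\big((1-t)\calT_1\Pi+t\calT\big)$ for $0\le t\le1$. The operator $A_0$ has rank at most three, norm at most $C$, and spectral radius at least $c_0$. Moreover $\|A_t-A_0\|\le C\tau^2$. By the Cayley--Hamilton theorem, $A_0$ is annihilated by a polynomial $\chi(\zeta)=\zeta\prod_{i=1}^3(\zeta-\zeta_i)$ with $|\zeta_i|\le C$. Choose $r\in[c_0/4,3c_0/4]$ at distance at least $c_0/16$ from each $|\zeta_i|$. On the circle $|\zeta|=r$ we have $|\chi(\zeta)|\ge c$. Dividing $\chi(\zeta)-\chi(A_0)$ by $\zeta-A_0$, we see that $\|(\zeta-A_0)^{-1}\|\le C$ there.

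Consequently, if $\tau$ is a small enough absolute constant, the circle lies in the resolvent set of every $A_t$. The spectral projection of $A_t$ associated with the exterior of the circle depends continuously on $t$ and is nonzero for $t=0$. A nonzero projection has norm at least one, so it is nonzero for $t=1$ as well. Since $\calT$ is compact, it has an eigenvalue $\mu$ with $|\mu|\ge c_0\tau^2\delta/4$. By Claim 1, $|\mu|\le C\tau^2\delta<1$.

Let $b$ be an eigenfunction. By \eqref{semigroup}, $(\calS b)\circ M-\mu\,\calS b$ is constant in $\overline B_1$. Subtracting the constant $(\calS b)(0)$ from $b$ completes the proof.
\end{proof}

\subsection{Proofs of Theorems~\ref{main} and \ref{degenerate}}\label{sub:proofs}
If $\calL_\phi u=0$ in a domain of $\R^n$, then $u$, regarded as a function of $(x,x')\in\R^n\times\R^m$, is a solution for the potential $\phi(x)+|x'|^2/2$. So it is enough to prove Theorem~\ref{degenerate} for $n=3$ and Theorem~\ref{main} for $n=3,4$.

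Fix $\tau$, $\mu$ and $u$ as in Proposition~\ref{eigen}, and let $\phi:=\phi_\infty-\phi_\infty(0)$. By \eqref{recursion}, $\phi(Mx)=\kappa\phi(x)$ in $B_2$. We extend $\phi$ from $B_2$ and $u$ from $\overline B_1$ to $\R^n$ by the rules
\begin{equation}\label{selfsimilar}
\phi(Mx)=\kappa\,\phi(x),\qquad u(Mx)=\mu\,u(x).
\end{equation}
Both functions are smooth in $\R^n\setminus\{0\}$, and $\calL_\phi u=0$ there. In $B_1$, the function $u$ is the uniform limit of the smooth solutions $u_k$ with boundary values $u$. Since the equations are real, any real linear combination of $\mathrm{Re}\,u$ and $\mathrm{Im}\,u$ is a uniform limit of real solutions. As $\tau$ is now fixed, we have $ch^{1-n/4}\le|\mu|\le Ch^{1-n/4}$.

\begin{proof}[Proof of Theorem~\ref{degenerate}]
Take $n=3$ and $P=I$, so that $M=\tau\diag(\delta,\delta,h)$ with $\delta=h^{1/4}$. The potentials satisfy \eqref{pinched}. Their limit is constant on $\partial B_1$, and so it is strictly convex in $B_1$ by \cite{C1}.

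We claim that $\partial_3u\not\equiv0$ in $\R^3\setminus\{0\}$ if $h$ is small. Otherwise $u=u(y)$. Since $D^2\phi=I$ near the point $(0,0,\frac34)$, the function $u(y)$ is harmonic near $y=0$. It is even, vanishes at the origin, and satisfies $u(\tau\delta y)=\mu u(y)$. As $u\not\equiv0$, its Taylor series shows that $\mu=(\tau\delta)^m$ for some $m\ge2$. This contradicts $|\mu|\ge c\delta$ when $h$ is small.

Hence there are points $x,x'$, differing only in the third coordinate, with $u(x)\ne u(x')$. By \eqref{selfsimilar},
\[
\frac{|u(M^jx)-u(M^jx')|}{|M^jx-M^jx'|^\alpha}=\Big(\frac{|\mu|}{(\tau h)^\alpha}\Big)^j\,\frac{|u(x)-u(x')|}{|x-x'|^\alpha}.
\]
Similarly, if $B\Subset\R^3\setminus\{0\}$ is a ball on which $\partial_3u\ne0$, then
\[
\int_{M^j(B)}|\partial_3u|^p=\Big(\frac{|\mu|^p\kappa^{3/2}}{(\tau h)^p}\Big)^j\int_B|\partial_3u|^p .
\]
The two numbers in parentheses are at least $ch^{1/4-\alpha}$ and $c(p)h^{3(2-p)/4}$. Both exceed $1$ for small $h$, because $\alpha>\frac14$ and $p>2$. So $u$ is neither $C^\alpha$ nor $W^{1,p}$ near the origin. The pairs $(c_1,c_2)\in\R^2$ for which $c_1\mathrm{Re}\,u+c_2\mathrm{Im}\,u$ has one of these two properties near the origin lie in the union of two proper subspaces. Any other pair gives the theorem.
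\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $n\in\{3,4\}$ and $P$ cyclic, so that \eqref{pinched-hess} holds. Then $M^n=rI$ with $r:=\kappa^{n/2}$, and \eqref{selfsimilar} gives
\begin{equation}\label{dilation}
\phi(rx)=r^2\phi(x),\qquad|u(rx)|=r^a|u(x)|,\qquad a:=\frac{2\log|\mu|}{\log\kappa}>0 .
\end{equation}
As $h\to0$, the exponent $a$ tends to $2-n/2$, which is $\frac12$ for $n=3$ and $0$ for $n=4$. Fix $h$ so that $a<\alpha$. From now on constants may depend on $h$ and $u$. Since $u(0)=0$ and $u\not\equiv0$, the real or the imaginary part of $u$ fails to be $C^\alpha$ at the origin. This proves (b).

Near $\partial B_1$, the function $\phi$ equals $|x|^2/2$ plus a constant. Let $\hat\phi$ be equal to this quadratic polynomial in $B_1$ and to $\phi$ outside $B_1$. Then $\hat\phi\in C^\infty(\R^n)$, and it satisfies \eqref{hess}. In $M^{-k}(B_1)$ it differs from $\kappa^{-k}\phi_k(M^kx)$ by a constant. Therefore
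\[
\hat u_k(x):=\mu^{-k}u_k(M^kx)
\]
solves $\calL_{\hat\phi}\hat u_k=0$ in $M^{-k}(B_1)$. Lemma~\ref{inclusion}, applied to real and imaginary parts, gives
\[
\sup_{B_1}|u_k-u|\le C\sup_{M^k(B_1)}|u|\le C|\mu|^k .
\]
Thus $|\hat u_k-u|\le C$ in $M^{-k}(B_1)$, and these sets exhaust $\R^n$. By the Schauder estimates, a subsequence of $\hat u_k$ converges to a smooth entire solution $\hat u$ of $\calL_{\hat\phi}\hat u=0$ with $|\hat u-u|\le C$.

By \eqref{dilation}, $\hat u$ is unbounded and $|\hat u(x)|\le C(1+|x|)^a$. Outside $B_1$ the coefficients of $\calL_{\hat\phi}$ are smooth and invariant under $x\mapsto x/r$. The scaled interior estimates then give $|D\hat u(x)|\le C(1+|x|)^{a-1}$, so $D\hat u$ is bounded. The real or the imaginary part of $\hat u$ is nonconstant, and (a) follows.
\end{proof}

We close with a consequence for second derivatives. In the last proof $|D^2u(rx)|=r^{a-2}|D^2u(x)|$, so $D^2u\notin L^p$ near the origin for $p\ge n/(2-a)$. This threshold tends to $2$ as $h\to0$. Hence, for $n\ge3$ and any $p>2$, the continuity of the density in the $W^{2,p}$ estimate of \cite{GN2} cannot be replaced by the uniform ellipticity condition \eqref{hess}, even when $f=0$.

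\begin{thebibliography}{GN2}

\bibitem[C1]{C1} L. A.~Caffarelli. {\em A localization property of viscosity solutions to the Monge--Amp\`ere equation and their strict convexity.} Ann. of Math. {\bf 131}, 129--134, 1990.

\bibitem[C2]{C2} L. A.~Caffarelli. {\em Some regularity properties of solutions of Monge--Amp\`ere equation.} Comm. Pure Appl. Math. {\bf 44}, 965--969, 1991.

\bibitem[CG]{CG} L. A.~Caffarelli and C. E.~Guti\'errez. {\em Properties of the solutions of the linearized Monge--Amp\`ere equation.} Amer. J. Math. {\bf 119}, 423--465, 1997.

\bibitem[DFS]{DFS} G.~De Philippis, A.~Figalli and O.~Savin. {\em A note on interior $W^{2,1+\varepsilon}$ estimates for the Monge--Amp\`ere equation.} Math. Ann. {\bf 357}, 11--22, 2013.

\bibitem[D]{D} S. K.~Donaldson. {\em Interior estimates for solutions of Abreu's equation.} Collect. Math. {\bf 56}, 103--142, 2005.

\bibitem[GiT]{GiT} D.~Gilbarg and N. S.~Trudinger. {\em Elliptic partial differential equations of second order.} Springer, 2001.

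\bibitem[G]{G} C. E.~Guti\'errez. {\em The Monge--Amp\`ere equation.} Birkh\"auser, Boston, 2001.

\bibitem[GH]{GH} C. E.~Guti\'errez and Q.~Huang. {\em Geometric properties of the sections of solutions to the Monge--Amp\`ere equation.} Trans. Amer. Math. Soc. {\bf 352}, 4381--4396, 2000.

\bibitem[GN1]{GN1} C. E.~Guti\'errez and T.~Nguyen. {\em Interior gradient estimates for solutions to the linearized Monge--Amp\`ere equation.} Adv. Math. {\bf 228}, 2034--2070, 2011.

\bibitem[GN2]{GN2} C. E.~Guti\'errez and T.~Nguyen. {\em Interior second derivative estimates for solutions to the linearized Monge--Amp\`ere equation.} Trans. Amer. Math. Soc. {\bf 367}, 4537--4568, 2015. arXiv:1208.5097.

\bibitem[KM]{KM} A. V.~Kolesnikov and E.~Milman. {\em Local $L^p$-Brunn--Minkowski inequalities for $p<1$.} Mem. Amer. Math. Soc. {\bf 277}, 2022.

\bibitem[L]{L} N. Q.~Le. {\em Analysis of Monge--Amp\`ere equations.} Graduate Studies in Mathematics 240, Amer. Math. Soc., 2024.

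\bibitem[LN1]{LN1} N. Q.~Le and T.~Nguyen. {\em Global $W^{2,p}$ estimates for solutions to the linearized Monge--Amp\`ere equations.} Math. Ann. {\bf 358}, 629--700, 2014.

\bibitem[LN2]{LN2} N. Q.~Le and T.~Nguyen. {\em Global $W^{1,p}$ estimates for solutions to the linearized Monge--Amp\`ere equations.} J. Geom. Anal. {\bf 27}, 1751--1788, 2017.

\bibitem[M]{M} N. G.~Meyers. {\em An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations.} Ann. Scuola Norm. Sup. Pisa (3) {\bf 17}, 189--206, 1963.

\bibitem[Sa]{Sa} M. V.~Safonov. {\em Unimprovability of estimates of H\"older constants for solutions of linear elliptic equations with measurable coefficients.} Math. USSR-Sb. {\bf 60}, 269--281, 1988.

\bibitem[S]{S} O.~Savin. {\em A Liouville theorem for solutions to the linearized Monge--Amp\`ere equation.} Discrete Contin. Dyn. Syst. {\bf 28}, 865--873, 2010.

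\bibitem[Sc]{Sc} T.~Schmidt. {\em $W^{2,1+\varepsilon}$ estimates for the Monge--Amp\`ere equation.} Adv. Math. {\bf 240}, 672--689, 2013.

\bibitem[SvH]{SvH} Y.~Shenfeld and R.~van Handel. {\em Mixed volumes and the Bochner method.} Proc. Amer. Math. Soc. {\bf 147}, 5385--5402, 2019.

\bibitem[TZ]{TZ} L.~Tang and Q.~Zhang. {\em Interior $C^{1,\alpha}$ regularity on the linearized Monge--Amp\`ere equation with VMO type coefficients.} arXiv:1810.04507, 2018.

\bibitem[TW]{TW} N. S.~Trudinger and X.-J.~Wang. {\em The Bernstein problem for affine maximal hypersurfaces.} Invent. Math. {\bf 140}, 399--422, 2000.

\bibitem[WZ]{WZ} L.~Wang and B.~Zhou. {\em Interior $C^{1,\alpha}$ estimates for the linearized Monge--Amp\`ere equation in two dimensions.} arXiv:2608.22180, 2026.

\bibitem[W]{W} X.-J.~Wang. {\em Some counterexamples to the regularity of Monge--Amp\`ere equations.} Proc. Amer. Math. Soc. {\bf 123}, 841--845, 1995.

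\end{thebibliography}

\end{document}
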